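\documentclass{amsart}

\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Qq}{\mathcal Q}
\newcommand{\f}{\varphi}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\coef}{\operatorname{coef}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title[Haagerup property and $\ell^2$-Betti numbers]{A criterion for the Haagerup property by $\ell^2$-Betti numbers of subgroups}
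\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Haagerup property, $\ell^2$-Betti numbers, division rings, free pro-$p$ groups, parafree groups}

\begin{abstract}
We prove that a countable residually rationally solvable group, for instance a residually torsion-free nilpotent one, has the Haagerup property if and only if all its subgroups with vanishing first $\ell^2$-Betti number have it. The group is obtained from such subgroups by passing to subgroups and forming free products, directed unions and extensions with quotient $\Z$. It follows that every countable subgroup of a free pro-$p$ group, and in particular every finitely generated parafree group, has the Haagerup property and has vanishing $\ell^2$-Betti numbers in all degrees at least $2$.
\end{abstract}

\maketitle

\section{Introduction}

In what follows, $G$ is a countable discrete group with neutral element $e$, and $\beta_j(G)$ is its $j$-th $\ell^2$-Betti number \cite{Luck}. Modules are left modules unless stated otherwise.

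The group $G$ has the Haagerup property if some unitary representation of $G$ has a proper $1$-cocycle \cite{ccjjv}. Delabie, Jolissaint and Zumbrunnen \cite{DJZ} showed that this is equivalent to the existence of a $C_0$-dynamical system with an invariant mean on a $\sigma$-finite measure space. To apply either characterization, one must produce a representation or an action, and these usually come from geometry. Groups defined by algebraic conditions need not come with any geometry. An example is given by Baumslag's \textit{parafree} groups \cite{Bau}, the residually nilpotent groups whose quotients by the terms of the lower central series are those of a free group.

\par\vspace{2mm}
One source of cocycles requires no geometry: if $\beta_1(G)>0$, the regular representation has unbounded cocycles. Call a subgroup $L$ of $G$ \textit{rigid} if $\beta_1(L)=0$. Cocycles of the regular representation are bounded on every non-amenable rigid subgroup \cite{BV,PT}. This suggests a question: is the Haagerup property of $G$ decided by its rigid subgroups? We give a positive answer for the following class.

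\begin{definition}\label{RRS}
The group $G$ is \textit{residually rationally solvable} (RRS for short) if it has normal subgroups $G=G_0\ge G_1\ge\cdots$ such that $\bigcap_mG_m=\{e\}$ and every $G_m/G_{m+1}$ is torsion-free abelian.
\end{definition}

\begin{remark}
The class of RRS groups is closed under subgroups. It contains all residually torsion-free nilpotent groups and all residually finite rationally solvable (RFRS) groups. Its members are locally indicable, \textit{i.e.} each non-trivial finitely generated subgroup maps onto $\Z$. In particular they are torsion-free.
\end{remark}

The answer comes from a decomposition of $G$, for which we need one more notion.

\begin{definition}\label{built}
A family $\Y$ of subgroups of $G$ is \textit{inductive} if a subgroup $K$ belongs to $\Y$ in each of the following cases:
\begin{enumerate}
\item[(i)] all finitely generated subgroups of $K$ belong to $\Y$;
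\item[(ii)] $K$ has a normal subgroup $N\in\Y$ with $K/N\cong\Z$.
\end{enumerate}
We say that $G$ is \textit{built from} a family $\mathcal X$ of its subgroups if $G$ belongs to every inductive family containing $\mathcal X$.
\end{definition}

\begin{remark}\label{permanence}
The Haagerup property passes to subgroups, free products, directed unions and extensions with amenable quotient \cite[Chapter 6]{ccjjv}. Hence a group built from subgroups with the Haagerup property has it too.
\end{remark}

\begin{theorem}\label{main}
An RRS group $G$ has the Haagerup property if and only if all its rigid subgroups have it. More precisely, suppose that $G$ is also non-trivial and finitely generated, and let $\Ll$ be the set of its maximal rigid subgroups. Then:
\begin{enumerate}
\item[(1)] every rigid subgroup lies in a member of $\Ll$, and every $g\neq e$ lies in exactly one member of $\Ll$;
\item[(2)] $G$ is built from its subgroups of the form $L_1*\cdots*L_r*F$, where $F$ is free and each $L_i$ is contained in a member of $\Ll$;
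\item[(3)] for every $j\ge2$ one has
\[
\beta_j(G)=\sum_{L}\beta_j(L),
\]
where $L$ runs through representatives of the conjugacy classes in $\Ll$.
\end{enumerate}
\end{theorem}

Thus an RRS group has the Haagerup property as soon as all its non-amenable subgroups have positive first $\ell^2$-Betti number. No assumption is made on presentations or on cohomological dimension, which makes the following application possible.

\begin{corollary}\label{prop}
Let $G$ be a countable subgroup of a free pro-$p$ group, for instance a finitely generated parafree group. Then:
\begin{enumerate}
\item[(a)] $G$ has the Haagerup property;
\item[(b)] $\beta_j(G)=0$ for every $j\ge2$;
\item[(c)] if $G$ is parafree and is the fundamental group of a finite aspherical $2$-complex, then $H_2(G;\Z)=0$.
\end{enumerate}
\end{corollary}

By (a), these groups have $C_0$-dynamical systems with invariant means \cite{DJZ} and satisfy the Baum--Connes conjecture with coefficients \cite{HK}. Assertion (c) is Baumslag's Parafree Conjecture (see \cite{FK}) for groups with a finite $2$-dimensional classifying space.

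In dimension two, the method also reaches groups that are themselves rigid.

\begin{theorem}\label{dimtwo}
Let $G$ be a finitely generated RRS group of cohomological dimension at most $2$. Then $G$ is built from its free subgroups if and only if $\beta_2(G)=0$. In that case $G$ has the Haagerup property.
\end{theorem}

\begin{remark}
The closest earlier results known to us are the following. Kielak \cite{Kie} used series expansions in a division ring to characterize the RFRS groups that virtually fibre. Fisher \cite{Fis} and Fisher--Klinge \cite{FK} proved Theorem \ref{dimtwo}, with stronger conclusions, for RFRS groups and for residually (poly-$\Z$ virtually nilpotent) groups, respectively. In \cite{FK} the Parafree Conjecture in dimension two is related to the vanishing of $\beta_2$. These results start from the vanishing of an $\ell^2$-Betti number of $G$, whereas Theorem \ref{main} assumes none. Part (1) is related to the comparison of $L^2$-compressed and $L^2$-independent subgroups studied in \cite{JKS}.

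We do not settle the question above for arbitrary groups, or even for all locally indicable ones. In the proof of Theorem \ref{main}, the RRS hypothesis is needed beyond local indicability only in Proposition \ref{descent}.
\end{remark}

\par\vspace{2mm}
Two known theorems are used throughout. Let $\U(G)$ be the algebra of operators affiliated with the von Neumann algebra of $G$.

\begin{theorem}[Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JL}]\label{JLthm}
Let $G$ be locally indicable. The division closure $\D$ of $\C G$ in $\U(G)$ is a division ring. For $K\le G$, let $\D(K)\subset\U(K)$ be its division subring generated by $\C K$. If $N$ is normal in $K$ and $K/N$ is infinite cyclic, generated by $tN$, then the powers of $t$ are linearly independent over $\D(N)$.
\end{theorem}

Consequently, the von Neumann rank of a matrix over $\C G$ is its rank over $\D$, and
\begin{equation}\label{betti}
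\beta_j(K)=\dim_\D\Tor_j^{\C K}(\D,\C)\qquad(K\le G);
\end{equation}
see \cite[Chapter 10]{Luck}. The second result is the almost stability theorem. Two functions are \textit{almost equal} if they differ at only finitely many points.

\begin{theorem}[Dicks and Dunwoody {\cite[Theorem III.8.5]{DD}}]\label{AST}
Let a group $H$ act on a set $E$ with finite stabilizers, and let $V$ be an $H$-stable almost equality class of functions from $E$ to a non-empty set. Then $V$ is the vertex set of an oriented $H$-tree with finite edge stabilizers.
\end{theorem}

\par\vspace{2mm}
Here is an outline of the proof of Theorem \ref{main}. Following Peterson and Thom \cite{PT}, we work with cocycles whose values are affiliated operators, in our case elements of $\D$. These values are rational expressions in elements of $G$. Expanding them as Laurent series along a homomorphism onto $\Z$ gives cocycles of the kernel, with expressions that are no more complicated. In Section 2 we show that this process ends with finitely supported cocycles.

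In Section 3, Theorem \ref{AST} turns the latter cocycles into free product decompositions. A homological argument, run back up through the same process, shows that the factors lie in rigid subgroups. Section 4 contains the proofs of Corollary \ref{prop} and Theorem \ref{dimtwo}.

\section{Proof of Theorem \ref{main}, Part 1}

From now on $G$ is an RRS group, $(G_m)$ is a series as in Definition \ref{RRS}, and $\D$ is as in Theorem \ref{JLthm}.

Let $K\le G$, let $\f:K\to\Z$ be onto with kernel $N$, and choose $t\in K$ with $\f(t)=1$. Then $\bigoplus_i\D(N)t^i$ is a skew Laurent polynomial ring over a division ring. It is therefore an Ore domain, and $\D(K)$ is its division ring of fractions. So $\D(K)$ embeds in the division ring $\D(N)((t))$ of skew Laurent series. When $a\in\D(K)$ is written as $\sum_ia_it^i$, we call the elements $a_i\in\D(N)$ the \textit{coefficients} of $a$.

\par\vspace{2mm}
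The next definition and lemma are a version of the complexity of Dicks, Herbera and S\'anchez \cite{DHS}, which is also central in \cite{JL}. We prove the statement in the form we need. The natural sum of ordinals is denoted by $\oplus$. It is commutative and strictly increasing in each variable, and the ordinals below any $\omega^\gamma$ are closed under it.

\begin{definition}
\textit{Monomials} and \textit{sums} are formal expressions, with values in $\D$, defined recursively together with their \textit{complexity} $|\cdot|$.
\begin{enumerate}
\item[(1)] A monomial is an expression $\mu=\lambda x_1^{-1}\cdots x_r^{-1}g$, where $\lambda\in\C\setminus\{0\}$, $r\ge0$, $g\in G$, and the $x_j$ are normalized sums with non-zero values. We set
\[
|\mu|=\omega^{|x_1|}\oplus\cdots\oplus\omega^{|x_r|}.
\]
Its \textit{letters} are the \textit{final letter} $g$ and the \textit{inner letters}, which are the letters of the $x_j$.
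\item[(2)] A sum is an expression $x=\mu_1+\cdots+\mu_s$, where $s\ge0$ and the $\mu_k$ are monomials. Its letters are those of the $\mu_k$, and we set
\[
|x|=\omega^{|\mu_1|}\oplus\cdots\oplus\omega^{|\mu_s|}.
\]
It is \textit{normalized} if $s\ge1$ and the final letter of $\mu_1$ is $e$.
\end{enumerate}
An expression is \textit{over} a subgroup $K$ if all its letters lie in $K$.
\end{definition}

We use the same symbol for an expression and its value. The monomials of complexity $0$ are the $\lambda g$. All complexities are smaller than $\varepsilon_0$, so a proper subexpression has strictly smaller complexity.

Conjugating all letters by an element of $G$ conjugates the value and preserves the complexity. Moving final letters to the right in this way, we obtain two rules for expressions over a subgroup $K$.
\begin{enumerate}
\item[(R1)] A product $\mu\mu'$ of monomials is a monomial of complexity $|\mu|\oplus|\mu'|$.
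\item[(R2)] The inverse of a sum $x$ with non-zero value is a monomial of complexity $\omega^{|x|}$. Indeed, $x=x'g$ with $x'$ normalized and $|x'|=|x|$, and then $x^{-1}=(g^{-1}x'g)^{-1}g^{-1}$.
\end{enumerate}
Hence the values of the sums over $K$ form a division ring, which is $\D(K)$.

\begin{lemma}\label{coefficients}
Let $K,\f,N,t$ be as above.
\begin{enumerate}
\item[(i)] Let $\mu$ be a monomial over $K$ with an inner letter outside $N$. Then every coefficient of $\mu$ is a finite sum of monomials over $N$ of complexity less than $|\mu|$.
\item[(ii)] Let $x$ be a normalized sum over $K$ with a letter outside $N$. Then every coefficient of $x$ is a sum over $N$ of complexity less than $|x|$.
\end{enumerate}
\end{lemma}
\begin{proof}
First observe that if all inner letters of a monomial $\mu$ over $K$ lie in $N$, and $g$ is its final letter, then
\begin{equation}\label{homogeneous}
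\mu=\mu't^{\f(g)},
\end{equation}
where $\mu'$ is a monomial over $N$ with the same inner letters and the same complexity. We prove (i) and (ii) together, by induction on the construction of the expression.

(ii) Write $x=\mu_1+\cdots+\mu_s$ and fix $i\in\Z$. If $\mu_k$ has an inner letter outside $N$, then by (i) its $i$-th coefficient is a sum of complexity less than $\omega^{|\mu_k|}$. Otherwise \eqref{homogeneous} applies: this coefficient is a sum of complexity $\omega^{|\mu_k|}$ if $\f$ maps the final letter of $\mu_k$ to $i$, and is the empty sum if not.

So the $i$-th coefficient of $x$ is a sum over $N$ of complexity at most $|x|$. Equality forces all inner letters to lie in $N$ and all final letters to have image $i$. Since $x$ is normalized, we would then have $i=0$, and $x$ would be over $N$. This is excluded.

(i) Write $\mu=\lambda x_1^{-1}\cdots x_r^{-1}g$. If $x_j$ is over $N$, then $x_j^{-1}$ is a monomial over $N$ of complexity $\omega^{|x_j|}$. Suppose that $x_j$ is not over $N$. By (ii), $x_j=\sum_{i\ge p}y_it^i$, where $y_p\neq0$ and the $y_i$ are sums over $N$ with $|y_i|<|x_j|$. Put $u=y_pt^p$ and $v=x_j-u$, so that
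\[
x_j^{-1}=\sum_{q\ge0}(-1)^qu^{-1}(vu^{-1})^q.
\]
Each coefficient of this series is a finite sum of products, up to sign. The factors in these products are conjugates, by powers of $t$, of $y_p^{-1}$ and of monomials of the $y_i$. Each factor is a monomial over $N$ of complexity less than $\omega^{|x_j|}$, by (R2) in the case of $y_p^{-1}$. By (R1) the same holds for each product.

At least one $x_j$ is not over $N$. Multiplying the series and using (R1) again, we obtain only monomials over $N$ of complexity less than $\omega^{|x_1|}\oplus\cdots\oplus\omega^{|x_r|}$.
\end{proof}

A monomial whose inner letters all lie in $N$ is not simplified by $\f$. In the kernel it may even be replaced by arbitrarily many conjugates. The next proposition shows that, in an RRS group, this cannot go on forever. For $M\subset\D(K)$, we write $\coef(M)$ for the complex linear span of all coefficients of all elements of $M$.

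\begin{proposition}\label{descent}
Let $\Qq$ be a non-empty set of pairs $(H,M)$, where $H\le G$ is finitely generated and $M$ is a finitely generated $\C H$-submodule of $\D$ not contained in $\C G$. Then there exist
\begin{enumerate}
\item[(i)] a pair $(H,M)\in\Qq$ and a subgroup $K\ge H$ with $M\subset\D(K)$,
\item[(ii)] an epimorphism $\f:K\to\Z$ with kernel $N$, and $t\in\f^{-1}(1)$,
\end{enumerate}
such that $\Qq$ contains no pair $(H',M')$ with $H'\le N$ and $M'\subset\coef(M)$.
\end{proposition}
\begin{proof}
A \textit{description} of $(H,M)\in\Qq$ consists of a finitely generated subgroup $K\ge H$ and a finite set $\Sigma$ of monomials over $K$ such that
\[
M\subset\sum_{\mu\in\Sigma}\C H\mu .
\]
We also require every $\mu\in\Sigma$ of positive complexity to have an inner letter different from $e$. This costs nothing, since a monomial with no such letter has a value of the form $\lambda g$ and may be replaced by a monomial of complexity $0$. Every pair has a description.

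To a description we attach the following quantities.
\begin{itemize}
\item The ordinal $\alpha=\max_{\mu\in\Sigma}|\mu|$. It is positive because $M\not\subset\C G$.
\item The largest depth $n$ of a monomial of complexity $\alpha$ in $\Sigma$. Here the \textit{depth} of $\mu$ is the largest $d$ such that $G_d$ contains all inner letters of $\mu$. It is finite because $\bigcap_dG_d=\{e\}$.
\item The largest integer $m$ such that $K\le G_m$. We have $m\le n$.
\item The rank $r\ge1$ of the free abelian group $KG_{m+1}/G_{m+1}$.
\end{itemize}
Choose a pair $(H,M)\in\Qq$ and a description $(K,\Sigma)$ for which $(\alpha,n-m,r)$ is lexicographically least. Let $\f:K\to\Z$ be an epimorphism that factors through $KG_{m+1}/G_{m+1}$, and choose $t$ with $\f(t)=1$.

Suppose that $(H',M')\in\Qq$ satisfies $H'\le N$ and $M'\subset\coef(M)$. Then $M'$ is generated by linear combinations of finitely many coefficients of elements $h\mu$ with $h\in H$ and $\mu\in\Sigma$. Each $h\mu$ is a monomial over $K$ of the same complexity as $\mu$. Its inner letters are conjugates of those of $\mu$, so it has the same depth, the $G_d$ being normal in $G$.

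By Lemma \ref{coefficients} and \eqref{homogeneous}, we can express these coefficients by a finite set $\Sigma'$ of monomials over $N$. Each of them either has complexity less than $\alpha$, or has complexity $\alpha$ and depth at most $n$. As before, we replace those without non-trivial inner letters. Let $K'\le N$ be generated by $H'$ and the letters of $\Sigma'$. Then $(K',\Sigma')$ is a description of $(H',M')$; denote its quantities by $\alpha',n',m',r'$.

We have $\alpha'\le\alpha$ and $m'\ge m$, and if $\alpha'=\alpha$ then $n'\le n$. Minimality therefore gives $\alpha'=\alpha$, $n'=n$ and $m'=m$. But $K'\le\ker\f$ now implies $r'<r$, a contradiction.
\end{proof}

\par\vspace{2mm}
We apply this to cocycles. Let $H\le G$ and let $b:H\to\D^k$ satisfy $b(gh)=b(g)+gb(h)$. Then $H$ acts on $\D^k$ by
\[
h\cdot v=hv+b(h),
\]
and every $h\neq e$ has exactly one fixed point, namely $(1-h)^{-1}b(h)$.

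\begin{definition}
A subgroup $S\le H$ is \textit{$b$-elliptic} if it fixes a point of $\D^k$, or equivalently if every coordinate of $b$ is a coboundary on $S$. Two cocycles on $H$, possibly with different numbers of coordinates, are \textit{equivalent} if they have the same elliptic subgroups. A finitely generated subgroup $H'\le H$ is \textit{$b$-finitary} if $b|_{H'}$ is equivalent to a cocycle with values in $(\C G)^l$ for some $l$.
\end{definition}

\begin{proposition}\label{finitary}
Suppose that $G$ is finitely generated, and let $b:G\to\D^k$ be a cocycle. Then $G$ is built from its $b$-finitary subgroups.
\end{proposition}
\begin{proof}
Let $\Y$ be an inductive family containing the $b$-finitary subgroups, and suppose that $G\notin\Y$. Let $\Qq$ be the set of pairs $(H,M)$ such that $H\notin\Y$ is finitely generated, $M\subset\D$ is a finitely generated $\C H$-module, and $b|_H$ is equivalent to a cocycle with values in some $M^l$.

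The values of a cocycle lie in the module generated by its values on generators. So $\Qq$ contains a pair with $H=G$. No pair in $\Qq$ has $M\subset\C G$. Take $(H,M),K,N,t$ from Proposition \ref{descent}, and let $c:H\to M^l$ be equivalent to $b|_H$.

The group $H/(H\cap N)$ is trivial or infinite cyclic, so $H\cap N\notin\Y$. Hence there is a finitely generated $H'\le H\cap N$ with $H'\notin\Y$. For $h\in H'$ write
\[
c(h)=\sum_ic_i(h)t^i .
\]
Left multiplication by $\D(N)$ acts on each coefficient separately. Thus every $c_i$ is a cocycle on $H'$, and for $h\neq e$ the coefficients of $(1-h)^{-1}c(h)$ are the elements $(1-h)^{-1}c_i(h)$. It follows that a subgroup of $H'$ is $c$-elliptic if and only if it is $c_i$-elliptic for all $i$.

The cocycles $H'\to\D$ form a finite-dimensional right $\D$-vector space. So finitely many of the coordinates of the $c_i$ span all the others. Together they form a cocycle $c'$ equivalent to $c|_{H'}$, hence to $b|_{H'}$. Its coordinates take values in a finitely generated submodule $M'$ of the $\C H'$-module $\coef(M)$. Then $(H',M')\in\Qq$, contrary to Proposition \ref{descent}.
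\end{proof}

\section{Proof of Theorem \ref{main}, Part 2}

For $K\le G$ and a $\C K$-module $M$, put
\[
T_j(K,M)=\Tor_j^{\C K}(\D,M),
\]
which is a left $\D$-vector space. Applying $\operatorname{Hom}_\D(-,\D)$ to the complex that computes it gives a natural isomorphism
\begin{equation}\label{duality}
H^j(K;\D)\cong\operatorname{Hom}_\D(T_j(K,\C),\D).
\end{equation}

\begin{lemma}\label{torinductive}
For every $\C G$-module $M$ and every $j$, the family of subgroups $K$ with $T_j(K,M)=0$ is inductive.
\end{lemma}
\begin{proof}
Condition (i) of Definition \ref{built} holds because group homology commutes with directed unions.

For (ii), suppose that $K/N\cong\Z$ and $T_j(N,M)=0$. Since $\D$ is free over $\D(N)$, we have $\Tor_j^{\C N}(\D(N),M)=0$. The ring $P=\bigoplus_i\D(N)t^i$ is isomorphic to $\D(N)\otimes_{\C N}\C K$ as a right $\C K$-module. Hence
\[
\Tor_j^{\C K}(P,M)=\Tor_j^{\C N}(\D(N),M)=0 .
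\]
Now $\D(K)$ is an Ore localization of $P$, and $\D$ is free over $\D(K)$. So $\D$ is flat as a right $P$-module, and $T_j(K,M)=\D\otimes_P\Tor_j^{\C K}(P,M)=0$.
\end{proof}

\begin{lemma}\label{support}
Let $S\le G$ be non-amenable, and let $\xi\in\D$ satisfy $(1-s)\xi\in\C G$ for all $s\in S$. Then $\xi\in\C G$.
\end{lemma}
\begin{proof}
By Kesten's criterion there is a finite set $F\subset S$ such that
\[
\Lambda=\sum_{s\in F}(1-s^{-1})(1-s)
\]
is invertible in the von Neumann algebra of $S$, hence in that of $G$. Since $\Lambda\xi\in\C G$, the operator $\xi$ is bounded, and its Fourier coefficients form a square-summable function on $G$.

Fix $s\in S\setminus\{e\}$. This function takes the same value at $g$ and at $s^{-1}g$ for all but finitely many $g$. As $s$ has infinite order, the function vanishes on all but finitely many cosets $\langle s\rangle g$, and it has finite support on each of the others.
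\end{proof}

Assume now that $G$ is non-trivial and finitely generated. Fix a cocycle $b:G\to\D^k$ whose coordinates form a basis of the right $\D$-vector space of all cocycles $G\to\D$. Let $X$ be the set $\D^k$ with the corresponding affine action, and define $\Delta$ by the exact sequence of $\C G$-modules
\begin{equation}\label{augmentation}
0\longrightarrow\Delta\longrightarrow\C[X]\longrightarrow\C\longrightarrow0,
\end{equation}
where $\C[X]$ is the permutation module with basis $X$.

\begin{lemma}\label{bottom}
Let $H$ be a $b$-finitary subgroup.
\begin{enumerate}
\item[(i)] $H$ is a free product of a free group and finitely many $b$-elliptic subgroups.
\item[(ii)] $T_j(H,\Delta)=0$ for every $j\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $c:H\to(\C G)^l$ be equivalent to $b|_H$. Let $Y$ be $\D^l$ with the affine action given by $c$, and let $V$ be the invariant subset $(\C G)^l$.

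The group $H$ acts freely on $E=G\times\{1,\dots,l\}$. So the module $\C^E$ is coinduced, and there is $f\in\C^E$ with $c(h)=hf-f$ for all $h\in H$. The map $v\mapsto v+f$ identifies the $H$-set $V$ with the almost equality class of $f$. By Theorem \ref{AST}, $V$ is the vertex set of an $H$-tree. Its edge stabilizers are trivial because $H$ is torsion-free, and its vertex stabilizers are $c$-elliptic, hence $b$-elliptic. Since $H$ is finitely generated, Bass--Serre theory gives (i).

(ii) For an $H$-set $Z$, consider the following property of the augmentation map:
\begin{equation}\label{star}
T_j(H,\C[Z])\to T_j(H,\C)\ \text{ is injective for $j=1$ and bijective for $j\ge2$.}
\tag{$\ast$}
\end{equation}
The set $V$ satisfies \eqref{star}, since the kernel of $\C[V]\to\C$ is the free $\C H$-module spanned by the edges of the tree.

Let $Z^\circ$ denote the set of points of $Z$ whose stabilizer in $H$ is non-amenable. By Shapiro's lemma, $T_j(H,\C[Z])$ is the direct sum of the spaces $T_j(H_z,\C)$ over representatives $z$ of the orbits. Amenable groups have vanishing $\ell^2$-Betti numbers in positive degrees \cite{CG}. Hence, by \eqref{betti}, $Z$ satisfies \eqref{star} if and only if $Z^\circ$ does.

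Lemma \ref{support} gives $V^\circ=Y^\circ$. A non-trivial element has only one fixed point in $X$ and only one in $Y$. So the map $z\mapsto H_z$ identifies each of $X^\circ$ and $Y^\circ$, equivariantly, with the set of non-amenable maximal elliptic subgroups of $H$. These are the same for $b$ and for $c$. Therefore $X^\circ\cong V^\circ$, and $X$ satisfies \eqref{star}. The long exact sequence of \eqref{augmentation} now gives (ii).
\end{proof}

\begin{proposition}\label{stabilizers}
The stabilizer in $G$ of every point of $X$ is rigid. Moreover, for $j\ge2$, the number $\beta_j(G)$ is the sum of the $\beta_j(G_x)$ over representatives $x$ of the orbits in $X$.
\end{proposition}
\begin{proof}
By Proposition \ref{finitary} and Lemmas \ref{torinductive} and \ref{bottom}, we have $T_j(G,\Delta)=0$ for all $j\ge1$. By \eqref{augmentation} and Shapiro's lemma, the map
\[
\bigoplus_{x\in G\backslash X}T_j(G_x,\C)\longrightarrow T_j(G,\C)
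\]
is therefore injective for $j=1$ and bijective for $j\ge2$. This proves the second assertion.

Every coordinate of $b$ is a coboundary on $G_x$. By the choice of $b$, the restriction map $H^1(G;\D)\to H^1(G_x;\D)$ is thus zero. By \eqref{duality}, so is the map $T_1(G_x,\C)\to T_1(G,\C)$. As this map is also injective, $\beta_1(G_x)=0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
A rigid subgroup $L$ has $H^1(L;\D)=0$ by \eqref{betti} and \eqref{duality}, so it fixes a point of $X$. Conversely, all point stabilizers are rigid by Proposition \ref{stabilizers}. Since every $g\ne e$ has exactly one fixed point, $\Ll$ is the set of non-trivial point stabilizers, and (1) holds.

Assertion (2) follows from Proposition \ref{finitary} and Lemma \ref{bottom}(i). The conjugacy classes in $\Ll$ correspond bijectively to the non-free orbits in $X$, so (3) follows from Proposition \ref{stabilizers}.

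Finally, let $G$ be any countable RRS group whose rigid subgroups have the Haagerup property. By (2) and Remark \ref{permanence}, every finitely generated subgroup of $G$ has the Haagerup property, and hence so does $G$. The converse holds because the property passes to subgroups.
\end{proof}

\section{Proofs of Corollary \ref{prop} and Theorem \ref{dimtwo}}

Free pro-$p$ groups are residually torsion-free nilpotent, so their countable subgroups are RRS. We use two further standard facts \cite{RZ}. Closed subgroups of free pro-$p$ groups are free. In a finitely generated free pro-$p$ group, elements that are linearly independent modulo the Frattini subgroup $\Phi$ are part of a basis.

For finitely generated groups, the next lemma is a known consequence of L\"uck's approximation theorem; compare \cite{Jai}. We need it for all countable groups.

\begin{lemma}\label{frattini}
Let $L$ be a countable subgroup of a free pro-$p$ group, with closure $\overline L$. If $a_1,\dots,a_r\in L$ are linearly independent in $\overline L/\Phi(\overline L)$, then $\beta_1(L)\ge r-1$.
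\end{lemma}
\begin{proof}
Let $\D$ be the division ring of $L$, and let $I_H$ denote the augmentation ideal of $\C H$. Since $T_1(L,\C)$ is the kernel of $\D\otimes_{\C L}I_L\to\D$, it suffices to show that the elements $1\otimes(a_i-1)$ are linearly independent. It is enough to do so in $\D\otimes_{\C H}I_H$ for every finitely generated $H\le L$ containing the $a_i$.

Choose a finite generating set of $H$ that contains the $a_i$. Then $\D\otimes_{\C H}I_H$ is presented by the Fox matrix of the relators of $H$. Over $\D$, finitely many rows of that matrix suffice; let $A$ be the resulting matrix over $\Z H$. Let $A'$ be obtained from $A$ by adding the $r$ standard basis rows that correspond to the $a_i$. We must prove that
\begin{equation}\label{ranks}
\rk_\D A'=\rk_\D A+r .
\end{equation}

The $a_i$ are part of a basis of the free pro-$p$ group $\overline H$. Let $Q$ be a finite continuous quotient of $\overline H$. As $\Z_p[Q]\rtimes Q$ is a pro-$p$ group, cocycles $H\to\Z_p[Q]$ can be prescribed arbitrarily on $a_1,\dots,a_r$. Their values on the generators lie in the kernel of $A$. Hence, viewing $A$ and $A'$ as linear maps between powers of $\Q_p[Q]$, we have
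\[
\rk A'=\rk A+r|Q| .
\]
Let $Q$ run through the quotients by a chain of open normal subgroups with trivial intersection. By L\"uck's theorem \cite{Luck94}, these ranks divided by $|Q|$ converge to the von Neumann ranks of $A'$ and $A$. This gives \eqref{ranks}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{prop}]
A finitely generated parafree group is residually torsion-free nilpotent, hence residually a finite $p$-group. Its pro-$p$ completion is that of a free group. So it is indeed a subgroup of a free pro-$p$ group.

Let $L\le G$ be non-abelian. Its closure is not procyclic, so Lemma \ref{frattini} applies with $r=2$. Thus every rigid subgroup of $G$ is abelian, and (a) follows from Theorem \ref{main}. Part (3) of that theorem gives (b) for finitely generated groups, and Lemma \ref{torinductive} extends it to $G$.

For (c), we may assume that $G$ is non-trivial. Let $d$ be the rank of $H_1(G;\Z)$. Lemma \ref{frattini}, applied in the pro-$p$ completion, gives $\beta_1(G)\ge d-1$. We compute the Euler characteristic in two ways, using (b):
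\[
1-d+\rk H_2(G;\Z)=\chi(G)=-\beta_1(G)\le1-d .
\]
The second homology of a $2$-complex is free abelian, so $H_2(G;\Z)=0$.
\end{proof}

The last proof needs two more results. By Jaikin-Zapirain and Linton \cite{JLin}, if a locally indicable group has cohomological dimension at most $2$ and $\beta_2=0$, then all its finitely generated subgroups are of type $FP_2$. By Dunwoody's theorem \cite[Theorem IV.3.13]{DD}, a torsion-free group of cohomological dimension at most $1$ over $\C$ is free.

\begin{proof}[Proof of Theorem \ref{dimtwo}]
If $G$ is built from free subgroups, then $\beta_2(G)=0$ by Lemma \ref{torinductive}, and $G$ has the Haagerup property by Remark \ref{permanence}.

Conversely, assume that $\beta_2(G)=0$. Every finitely generated $H\le G$ is then of type $FP$, so $H^2(H;-)$ commutes with direct sums. Call a map $a:H\to\D^l$ \textit{detecting} if its coboundary $\delta a$ has values in $(\C G)^l$ and the class
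\[
[\delta a]\in H^2(H;(\C G)^l)
\]
has non-zero restriction to every non-free subgroup of $H$. This class does not change when a $(\C G)^l$-valued map is added to $a$. Since $a$ is a cocycle modulo $(\C G)^l$, we can therefore arrange that it takes values in $M^l$, where $M$ is the $\C H$-module generated by the coordinates of its values on a finite generating set.

There is a detecting map on $G$. To see this, take a resolution
\[
0\to P_2\to P_1\to P_0\to\C\to0
\]
by finitely generated projective $\C G$-modules, and a split injection $P_2\to(\C G)^l$. The injection defines a class in $H^2(G;(\C G)^l)$. If this class vanishes on a subgroup $S$, then $P_2\to P_1$ splits over $\C S$, and $S$ is free by Dunwoody's theorem. Since $H^2(G;\D)=0$ by \eqref{duality}, the class has the form $[\delta a]$.

Suppose that $G\notin\Y$ for some inductive family $\Y$ containing the free subgroups. Let $\Qq$ be the set of pairs $(H,M)$ such that $H\notin\Y$ is finitely generated, $M\subset\D$ is a finitely generated $\C H$-module, and there is a detecting map $a:H\to M^l$. This set is non-empty. Such an $H$ is not free, so $[\delta a]\ne0$ and $M\not\subset\C G$.

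Take $(H,M),K,N,t$ from Proposition \ref{descent}, with a detecting map $a:H\to M^l$. As in the proof of Proposition \ref{finitary}, there is a finitely generated $H'\le H\cap N$ with $H'\notin\Y$. Write $a=\sum_ia_it^i$ on $H'$. The coordinates of $\delta a$ lie in
\[
\C G\cap\D(K)=\C K=\bigoplus_i\C N\,t^i,
\]
and the components of $\delta a|_{H'}$ in this decomposition are the $\delta a_i$. Since $H^2(H';-)$ commutes with direct sums, there is a finite set $I$ such that
\[
[\delta a]|_{H'}=\sum_{i\in I}[\delta a_i]\,t^i .
\]
Hence $(a_i)_{i\in I}$ is a detecting map on $H'$. After the adjustment described above, its coordinates lie in a finitely generated $\C H'$-module $M'\subset\coef(M)$. So $(H',M')\in\Qq$, which contradicts Proposition \ref{descent}.
\end{proof}

\end{document}
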